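# The Hochschild cohomology ring of an orbifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Hochschild cohomology ring of every smooth separated Deligne–Mumford stack of finite type over ℂ, together with its action on Hochschild homology. After a twist by the orbifold Gamma class, the HKR map identifies the cup product with an explicit product of polyvector fields on the inertia stack. This product involves a Pfaffian of the Atiyah class. We deduce the conjecture of Negron and Schedler that the Hochschild cohomology ring of a projective symplectic orbifold is its Chen–Ruan ring. We also obtain the multiplicative bigrading proposed by Căldăraru and Huang. The main tool is a Kashiwara–Vergne theorem for Lie algebras with a finite group of automorphisms.

## 1. Results

### 1.1 What was known

For a smooth variety, the Hochschild–Kostant–Rosenberg (HKR) map twisted by $\mathrm{td}^{1/2}$ is a ring isomorphism $H^*(X,\Lambda T_X)\cong HH^*(X)$. This is due to Kontsevich [Ko1] and Calaque–Van den Bergh [CV]. Dolgushev, Tamarkin and Tsygan [DTT] determined the module $HH_*(X)$ by proving formality of the homotopy calculus. Calaque, Rossi and Van den Bergh [CRV] gave an explicit module isomorphism.

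For orbifolds, the additive structure is known by Arinkin–Căldăraru–Hablicsek [ACH] and Fu–Porta–Scherotzke–Sibilla [FPSS]. The best results on the product were the following.

- Negron and Schedler [NS] computed an associated graded ring of $HH^*([X/G])$, and the ring itself for affine $X$. They showed that multiplicative formality **fails** for orbifolds. They conjectured that $HH^*\cong H^*_{CR}$ as rings for projective symplectic $[X/G]$.
- Căldăraru and Huang [CH], who describe the problem as open for at least twenty years, proposed a candidate product for abelian $G$. They also proposed a multiplicative bigrading in the Calabi–Yau case. Huang and Xu [HX] treated quotients of Calabi–Yau Fermat hypersurfaces.
- Belmans, Fu and Krug [BFK] computed the Hochschild–Serre cohomology of symmetric quotient stacks and of Hilbert schemes of points additively, and left the algebra structure open.

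We determine the product in general.

### 1.2 Notation

Let $\mathcal X$ be a smooth separated Deligne–Mumford stack of finite type over ℂ, with tangent bundle $T$. For a vector bundle $E$ put
$$\lambda(E)=\mathrm{Sym}^{\mathrm{rk}E}(E[-1])=\det E[-\mathrm{rk}E].$$
Tensor factors are reordered by the Koszul sign rule. Let $\omega=\lambda(T)^{-1}$ and
$$HS_k=\mathrm{Ext}^*_{\mathcal X\times\mathcal X}(\Delta_*\mathcal O,\Delta_*\omega^k).$$
Twisting by powers of $\mathrm{pr}_1^*\omega$ and composing makes $\bigoplus_k HS_k$ an algebra, the *Hochschild–Serre algebra*. It contains the ring $HS_0=HH^*(\mathcal X)$ and its module $HS_1=HH_{-*}(\mathcal X)$.

Let $I$ be the inertia stack and $N$ the normal bundle of $I\to\mathcal X$. Put
$$HT_k=H^*\big(I,\ \mathrm{Sym}(T_I[-1])\otimes\lambda(N)\otimes\omega^k\big).$$
Thus $HT_0=\bigoplus H^p(I,\Lambda^qT_I\otimes\det N)$ and $HT_1=\bigoplus H^p(I,\Omega^q_I)$. There is an additive isomorphism $\mathrm{HKR}:HT_k\to HS_k$, recalled in §4.2.

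The Atiyah class is a Lie bracket on $T[-1]$ [Ka]. We fix its sign in §4.1. Write $T|_I=\bigoplus_{0\le\theta<1}T_\theta$, where the tautological automorphism acts on $T_\theta$ by $e^{2\pi i\theta}$. Let $\mathrm{at}_\theta$ be the Atiyah class of $T_\theta$, and set
$$\widehat\Gamma=\prod_\theta\det\frac{\Gamma(1-\theta-\mathrm{at}_\theta/2\pi i)}{\Gamma(1-\theta)},\qquad c=\sum_\theta\mathrm{tr}\,\mathrm{at}_\theta .$$
These classes lie in $\bigoplus H^p(I,\Omega_I^p)$ and act on $HT_k$ by contraction. Up to normalization, $\widehat\Gamma$ is Iritani's Gamma class [Ir] and $c=c_1(T)$.

### 1.3 The product

Let $Z$ be a connected component of the classical fibre product $I\times_{\mathcal X}I$. It carries automorphisms $g_1$, $g_2$ and $g_3=g_1g_2$. They generate a finite group $H$ and define maps $e_i:Z\to I$. Put $V=T|_Z$, and write $x\mapsto\bar x$ for averaging over $H$. Define
$$V_i=V^{g_i},\quad N_i=(1-g_i)V,\quad T_Z=V^H,\quad N_Z=\{x\in V:\bar x=0\},\quad Q=V_3\cap N_Z .$$

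Let $S=\{0,1,\infty\}$ and $\mathbb P^\circ=\mathbb P^1\setminus S$, with base point $o=1/2$. Let $\gamma_1,\gamma_2$ be the standard counterclockwise loops around $0$ and $1$. Put $\gamma_3=\gamma_1\gamma_2$, with $\gamma_2$ traversed first. Let $C\to\mathbb P^1$ be the smooth projective $H$-cover with monodromy $\gamma_i\mapsto g_i$. Precisely, $H$ acts on the right, and the lift of $\gamma_i$ starting at a fixed point $\tilde o$ ends at $\tilde og_i$. Put
$$K=(H^1(C,\mathbb C)\otimes V)^H=K'\oplus K'',$$
where $K'$ and $K''$ are the parts of Hodge type $(1,0)$ and $(0,1)$.

**A determinant isomorphism.** Let $\iota:N_Z\to N_1\oplus N_2$ be the pair of projections, and put $b(y_1,y_2)=(1-g_1)y_1+g_1(1-g_2)y_2$. The complex
$$0\to N_Z\xrightarrow{\ \iota\ }N_1\oplus N_2\xrightarrow{\ \mathrm{pr}_{V_3}\circ b\ }Q\to0\tag{1}$$
is exact at both ends, because a vector or covector fixed by two of the $g_i$ is fixed by $H$.

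Send $(y_1,y_2)$ to the cocycle $\gamma_i\mapsto(1-g_i)y_i$, whose value on $\gamma_3$ is $b(y_1,y_2)$. This identifies the middle cohomology of (1) with the classes in $H^1(\mathbb P^\circ,V)$ that vanish near the punctures. These classes form $K$, where $v\in K$ corresponds to the cocycle $\gamma_i\mapsto g_i\int_{\gamma_i}v$. So (1) gives
$$\epsilon:\lambda(N_1)\otimes\lambda(N_2)\cong\lambda(K)\otimes\lambda(Q)\otimes\lambda(N_Z).$$

**The Pfaffian.** The quadratic expression
$$B(v)=\frac1{2|H|}\int_C[v,v]$$
polarizes to a morphism $\mathrm{Sym}^2(K[-1])\to T_Z[-1]$ in $D(Z)$. If $\mathrm{rk}K=2r$, summing over perfect matchings gives
$$\mathrm{Pf}:\lambda(K)\to\mathrm{Sym}^r(T_Z[-1]),$$
which is a class in $H^r(Z,\Lambda^rT_Z\otimes\det K^*)$. For odd rank put $\mathrm{Pf}=0$.

**Definition.** For $\alpha\in HT_k$ and $\beta\in HT_l$, let $\alpha\star\beta\in HT_{k+l}$ be the sum over $Z$ of the following classes.

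1. Form $e_1^*\alpha\otimes e_2^*\beta$ and apply $\epsilon$.
2. Map the four factors $\mathrm{Sym}(V_1[-1])$, $\mathrm{Sym}(V_2[-1])$, $\lambda(K)$, $\lambda(Q)$ to $\mathrm{Sym}(V_3[-1])$ and multiply them. The first two maps are induced by averaging $V_i\to T_Z\subset V_3$. The third is $\mathrm{Pf}$. The fourth is the inclusion.
3. Apply the Grothendieck trace $e_{3*}:H^*(Z,e_3^*F\otimes\lambda(N_Z))\to H^*(I,F\otimes\lambda(N))$, with $F=\mathrm{Sym}(T_I[-1])\otimes\omega^{k+l}$.

In short,
$$\alpha\star\beta=\sum_Ze_{3*}\big(\bar\alpha\wedge\bar\beta\wedge\mathrm{Pf}\wedge\det Q\big).$$

### 1.4 The theorems

**Theorem A.** *Put $\Psi(\alpha)=\mathrm{HKR}(\widehat\Gamma\lrcorner\,\alpha)$. For $\alpha\in HT_k$ and $\beta\in HT_l$,*
$$\Psi(\alpha)\cup\Psi(\beta)=\Psi\big(\alpha\star(e^{-kc/2}\lrcorner\,\beta)\big).$$
*In particular, $\Psi:(HT_0,\star)\to HH^*(\mathcal X)$ is an isomorphism of graded rings, and $\Psi:(HT_1,\star)\to HH_{-*}(\mathcal X)$ is an isomorphism of modules.*

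Recall that $\mathrm{age}\,g=\sum_\theta\theta\,\mathrm{rk}T_\theta$.

**Theorem B.** *The ring $HH^*(\mathcal X)$ is bigraded, if the image under $\Psi$ of $H^p(\Lambda^qT_I\otimes\det N)$ on the sector of $g$ is given bidegree $(p+\mathrm{age}\,g,\ q+\mathrm{age}\,g^{-1})$.*

This is the bigrading of [CH]. No Calabi–Yau or abelian hypothesis is needed.

**Theorem C.** *If $\mathcal X$ is proper and holomorphic symplectic, then $HH^*(\mathcal X)\cong H^*_{CR}(\mathcal X,\mathbb C)$ as graded rings.*

This proves the Negron–Schedler conjecture, without assuming that $\mathcal X$ is a global quotient.

Derived invariance gives two further consequences.

- By the derived McKay correspondence (see [BFK]), Theorem A for $[Y^n/S_n]$ gives a formula for the Hochschild–Serre algebra of $\mathrm{Hilb}^n(Y)$, for every smooth projective surface $Y$.
- Theorem C gives Ruan's cohomological hyperkähler resolution conjecture for every projective symplectic resolution that is Fourier–Mukai equivalent to its orbifold. Work of C. Nicol on the motivic form of that conjecture is announced in [HK, Remark 1.3].

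We do not treat the Gerstenhaber bracket, and we do not compare $\star$ with the candidate product of [CH].

**Method.** The cup product is convolution on the derived loop group. We put the multiplication of this group in a quadratic normal form using flat connections on $C$, in the spirit of Goldman–Millson [GM]. The Jacobian of the change of coordinates is a period determinant, and hence a product of Gamma factors, one for each puncture.

For $H=1$ this is the Kashiwara–Vergne problem, solved in [AM]. In that case Gamma functions appear in [Ko2, AET], and Hain [Ha] gave a Hodge-theoretic solution.

## 2. A period determinant

Let $\mathcal E$ be a vector bundle on $\mathbb P^1$ with $H^1(\mathcal E\otimes\Omega^1(S))=0$. Let $\nabla$ be a connection on $\mathcal E$ with logarithmic poles on $S$ and residues $R_0,R_1,R_\infty$. Put
$$\mathbb H=\mathbb H^1\big(\mathcal E(-o)\xrightarrow{\nabla}\mathcal E\otimes\Omega^1(S)\big).$$
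A flat section vanishing at $o$ is zero, so there is an exact sequence
$$0\to H^0(\mathcal E(-o))\to H^0(\mathcal E\otimes\Omega^1(S))\to\mathbb H\to H^1(\mathcal E(-o))\to0.\tag{2}$$
It identifies $\det\mathbb H$ with a line independent of $\nabla$. Trivialize this line and $\det\mathcal E_o$.

Classes in $\mathbb H$ are represented by pairs $(\eta,y)$, modulo pairs $(\nabla f,-f(o))$. Here $\eta$ is a closed one-form in the Dolbeault resolution of the logarithmic de Rham complex of $\mathcal E$, and $y\in\mathcal E_o$. Let $Y$ be parallel transport from $o$, and let $\rho$ be the monodromy. The natural map to $H^1(\mathbb P^\circ,o;\ker\nabla)=\mathcal E_o^{\oplus2}$ is
$$\mathrm{per}(\eta,y)=\Big(\rho(\gamma_i)\int_{\gamma_i}Y^{-1}\eta+(1-\rho(\gamma_i))y\Big)_{i=1,2}.$$
By Deligne's comparison theorem [De, Ch. II], it is an isomorphism if no residue has a positive integer eigenvalue.

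The following lemma is a version of the determinant formulas of Varchenko and Saito–Terasoma; see [ST]. We prove the exact form we need. Put $\kappa=\frac12-\frac{\log2}{2\pi i}$.

**Lemma 1.** *There is a nonzero constant $A(\mathcal E)$, independent of $\nabla$, such that*
$$\det\mathrm{per}=A(\mathcal E)\,\frac{\exp\big(-2\pi i\kappa\,\mathrm{tr}(R_0)-2\pi i\kappa\,\mathrm{tr}(R_1)\big)}{\prod_{s\in S}\det\Gamma(1-R_s)}.$$

*Proof.* The logarithmic connections on $\mathcal E$ form an affine space, on which $\det\mathrm{per}$ is entire. Put $F_{\mathcal E}=\det\mathrm{per}\cdot\prod_s\det\Gamma(1-R_s)$.

For $s\in S$, the inclusion of the complex of $\mathcal E$ into that of $\mathcal E(s)$ has quotient $\mathcal E_s\xrightarrow{R_s-1}\mathcal E_s$. So the induced map on $\mathbb H$ has determinant equal to a nonzero constant times $\det(1-R_s)$. The residue of $\mathcal E(s)$ at $s$ is $R_s-1$. Hence $F_{\mathcal E}/F_{\mathcal E(s)}$ is a nonzero constant. Deligne's theorem for $\mathcal E(nS)$, with $n$ large, now shows that $F_{\mathcal E}$ is holomorphic and nonzero near every point.

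Along a line $t\mapsto\nabla_t$, the spaces $\mathbb H$ form a free $\mathbb C[t]$-module by (2). A basis has constant volume. On the affine curve $\mathbb P^\circ$ it is represented by algebraic one-forms polynomial in $t$. By Gronwall's inequality, $\det\mathrm{per}$ has exponential type in $t$. The function $1/\prod_s\det\Gamma(1-R_s)$ is entire of order at most one. So on a general line $F_{\mathcal E}$ has order at most one and no zeros. By Hadamard's theorem, $\log F_{\mathcal E}$ is an affine function.

An automorphism of $\mathcal E$ multiplies $F_{\mathcal E}$ by a constant, so it preserves the linear part of $\log F_{\mathcal E}$. Write $\mathcal E=\bigoplus\mathcal O(n_j)$ and use the diagonal torus. The linear part then vanishes on off-diagonal entries. So it suffices to treat line bundles, and after twisting at $\infty$, to treat $\mathcal E=\mathcal O$.

Let $\nabla=d+r_0\,dz/z+r_1\,dz/(z-1)$ with $\mathrm{Re}\,r_j>0$, and put $f=z^{r_0}(1-z)^{r_1}$. The two periods of $\eta$ are
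$$(1-e^{-2\pi ir_j})\,f(o)^{-1}\int_j^of\eta,\qquad j=0,1.$$
Use the basis $dz/z,\ dz/(z-1)$. Replacing the second form by $df/(r_1f)$ does not change the determinant, which therefore equals
$$\frac{(1-e^{-2\pi ir_0})(1-e^{-2\pi ir_1})}{r_1f(o)}\int_0^1f\,\frac{dz}z=\frac{(2\pi i)^2\,e^{(\log2-\pi i)(r_0+r_1)}}{\Gamma(1-r_0)\Gamma(1-r_1)\Gamma(1+r_0+r_1)}.\qquad\square$$

## 3. A Kashiwara–Vergne theorem with a finite group

### 3.1 Statement

Fix a finite group $H$ with generators $g_1,g_2$. For an $H$-module $M$, define $M_i$, $N(M)$, $Q(M)$, $K(M)$ as we defined $V_i$, $N_Z$, $Q$, $K$. Put
$$W(M)=M_1\oplus M_2\oplus Q(M)\oplus K(M).$$
Then $W=\mathrm{Hom}_H(F,-)$ for a finite-dimensional $H$-module $F$. Let $\mathfrak f$ be the completed free Lie algebra on $F$, and let $\mathcal A=\widehat U(\mathfrak f)\rtimes H$.

If $H$ acts on a Lie algebra $\mathfrak g$ and $w=(x_1,x_2,q,v)\in W(\mathfrak g)$, put
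$$x_3=\bar x_1+\bar x_2+q+B(v).\tag{3}$$
Elements of $\exp(\mathfrak f)\rtimes H$ are series in the universal element $w\in W(\mathfrak f)$. They can be evaluated in any nilpotent $\mathfrak g$.

Given $a_i\in\exp(\mathfrak f)g_i$ for $i=1,2$, and an $H$-equivariant $\mathfrak g$-module $M$, define the Jacobian
$$J(w)=(J_1,J_2):N(M)\oplus W(M)\to M\oplus M$$
by the following identity in $\exp(\mathfrak g\ltimes M)\rtimes H$:
$$e^y\,a_i(w+\xi)\,e^{-y}=e^{J_i(w)(y,\xi)}\,a_i(w).$$
The analogous Jacobian of $e^yg_ie^{x_i+\xi}e^{-y}$ is
$$D_i(w):(1-g_i)M\oplus M_i\to M,\qquad(y,\xi)\mapsto(1-g_ie^{x_i})y+\frac{e^{x_i}-1}{x_i}\,\xi .$$

Write $\mathrm{Det}\,X=\det(X(w)X(0)^{-1})$. Let $M_{i,\theta}$ be the $e^{2\pi i\theta}$-eigenspace of $g_i$, and put
$$\widehat\Gamma_i=\prod_{0\le\theta<1}\det_{M_{i,\theta}}\frac{\Gamma(1-\theta-x_i/2\pi i)}{\Gamma(1-\theta)},\qquad\Gamma_i^+=\prod_{0<\theta\le1}\det_{M_{i,\theta}}\frac{\Gamma(\theta+x_i/2\pi i)}{\Gamma(\theta)}.$$
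All these are determinants of universal matrices over $\mathcal A$ with constant term $1$. We say that an identity between them holds *universally* if the corresponding identity for $\mathrm{tr}\log$ holds, degree by degree, in $\mathcal A/[\mathcal A,\mathcal A]$.

**Theorem 2.** *There exist $a_1,a_2$ as above and $u_1,u_2,u_3\in\exp\mathfrak f$ with the following properties, where $a_3=a_1a_2$.*

1. *$a_i=u_i\,g_ie^{x_i}\,u_i^{-1}$ for $i=1,2,3$.*
2. *$J(0)$ is invertible, and $J_i(0)v=g_i\int_{\gamma_i}v$ for $v\in K(M)$.*
3. *Universally, $\det u_2=\det u_3=e^{-\mathrm{tr}\,x_2/2}\det u_1$.*
4. *Universally,*
$$\mathrm{Det}\,J=\det u_1\cdot\mathrm{Det}\,D_1\cdot\mathrm{Det}\,D_2\cdot\frac{\widehat\Gamma_1\widehat\Gamma_2}{\widehat\Gamma_3}.$$

### 3.2 Construction

Join $o$ to $0$ and $1$ by segments, and to $\infty$ by the downward vertical ray. The lifts of these paths from $\tilde o$ end at points $p_1,p_2,p_3\in C$ with stabilizers $\langle g_i\rangle$. The loop $\gamma_3$ is a large counterclockwise circle reached along the third path. Let $\Sigma\subset C$ be the preimage of $S$.

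Applying $\partial$ to the Green operator of an invariant metric gives, after scaling, a bounded $H$-equivariant operator $G$ from measures on $C$ to $L^1$ forms of type $(1,0)$. The current $G\mu$ is $\partial$-exact, and $dG\mu=\mu$ when $\mu$ has total mass zero.

Represent $v=v'+v''$ by a holomorphic and an antiholomorphic form. Put
$$\delta_x=\sum_{h\in H}\big(h^{-1}x_1\,\delta_{p_1h}+h^{-1}x_2\,\delta_{p_2h}-h^{-1}x_3\,\delta_{p_3h}\big),$$
and solve by iteration the equation
$$\varphi=v'+G\big([v'',\varphi]+\delta_x\big).\tag{4}$$
Since $\varphi-v'$ is $\partial$-exact, we have $\int[v'',\varphi]=\int[v'',v']=|H|B(v)$. By (3), the argument of $G$ has mass zero. Therefore
$$d\varphi=[v'',\varphi]+\delta_x .$$
Thus $\nabla=d-v''-\varphi$ is an $H$-invariant flat connection on $C\setminus\Sigma$. It descends to $\mathbb P^\circ$. Let $a_i$ be its monodromy along $\gamma_i$. Explicitly, $a_i=g_iY(\tilde og_i)$, where $Y$ is the flat frame with $Y(\tilde o)=1$, continued along the lift of $\gamma_i$.

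Near any $p\in C$, let $s$ be the antiholomorphic solution of $ds=v''s$ with $s(p)=1$. In this gauge the connection form is $s^{-1}\varphi s$, and its differential is $\delta_x$. By Weyl's lemma it is meromorphic, with simple poles on $\Sigma$. At $p_i$ its polar part is $\frac{x_i}{2\pi i}\,d\log z_i$, where $z_1=z_3=z$ and $z_2=z-1$.

Consequently there is a unique flat frame near $p_i$ of the form
$$Y_i=s\,k_i\,z_i^{x_i/2\pi i},$$
with $k_i$ holomorphic, valued in $\exp\mathfrak f$, and equal to $1$ at $p_i$. Take $\arg z_i\in[-\pi,0]$ along the chosen paths, and put $u_i=Y_i(\tilde o)$. By uniqueness, $sk_i$ is $\langle g_i\rangle$-equivariant. So the monodromy in the frame $Y_i$ is $g_ie^{x_i}$. This proves assertion 1.

The map $\mathfrak f\to\mathcal A/[\mathcal A,\mathcal A]$ factors through the $H$-coinvariants of the abelianization. In this quotient $q$ and $v$ vanish, and
$$Y_1=z^{x_1/2\pi i}(1-z)^{x_2/2\pi i},\qquad Y_2=Y_3=z^{x_1/2\pi i}(z-1)^{x_2/2\pi i}.$$
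Evaluating at $o$ proves assertion 3 and gives $\det u_1=e^{(\kappa-1/2)\mathrm{tr}(x_1+x_2)}$.

Euler's reflection formula gives $\mathrm{Det}\,D_i=e^{\mathrm{tr}\,x_i/2}/(\Gamma_i^+\widehat\Gamma_i)$. So assertion 4 is equivalent to
$$\mathrm{Det}\,J=\frac{e^{\kappa\,\mathrm{tr}(x_1+x_2)}}{\Gamma_1^+\,\Gamma_2^+\,\widehat\Gamma_3}.\tag{5}$$

### 3.3 The Jacobian

**Reduction to matrices.** The algebra $\mathcal A$ is Morita equivalent to a completed path algebra. The degree $n$ part of $\mathcal A/[\mathcal A,\mathcal A]$ has as a basis the oriented cycles of length $n$. Traces in finite-dimensional representations of the quiver separate these cycles: the cyclic $n$-dimensional representation attached to one cycle gives nonzero trace to that cycle only.

It therefore suffices to prove (5) for finite-dimensional $M$ and small $w\in W(\mathfrak{gl}(M))$. For such $w$, the iteration (4) converges in $L^1$. By the local holomorphic description above, it also converges locally uniformly off $\Sigma$. The same holds for $\mathfrak{gl}(M)\ltimes M$. Our formal series are thus the Taylor series of the monodromies of actual connections.

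**The Jacobian as a period matrix.** The operator $\bar\partial-v''$ makes $C\times M$ a holomorphic bundle $\mathcal M$. Its invariant direct image $\mathcal E$ on $\mathbb P^1$ depends only on $v''$, and $\nabla$ is a logarithmic connection on $\mathcal E$. The groups $H^0(\mathcal E(-o))$ and $H^1(\mathcal E\otimes\Omega^1(S))$ vanish at $v''=0$, hence for small $v''$.

Let $t$ be a local coordinate at $p_i$ that is a root of $z_i^{\pm1}$. Then $\mathcal E$ has a local basis of sections $s\,t^jm$, with $m\in M_{i,\theta}$ and $0\le j<\mathrm{ord}\,g_i$. In this basis the residue is block triangular. Its diagonal blocks are
$$1-\theta-\frac{x_i}{2\pi i}\quad(i=1,2;\ 0<\theta\le1),\qquad\quad\theta+\frac{x_3}{2\pi i}\quad(i=3;\ 0\le\theta<1).\tag{6}$$

Differentiate the connection form in the direction $\xi=(\xi_1,\xi_2,\xi_Q,\xi'+\xi'')\in W(M)$. The result is a $\nabla$-closed form $\eta_\xi=\xi''+\psi$, where
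$$\psi=\xi'+G(v''\wedge\psi+\varphi\wedge\xi''+\delta_\xi),\qquad\xi_3=\bar\xi_1+\bar\xi_2+\xi_Q+\frac1{|H|}\int_Cv\wedge(\xi'+\xi'').\tag{7}$$
Locally write $\xi''=(\bar\partial-v'')f$ with $f$ smooth. Then $\eta_\xi-\nabla f$ is integrable and is holomorphic off $\Sigma$, so it has at most simple poles. Hence $\eta_\xi$ lies in the logarithmic Dolbeault complex, and we get a map
$$\Theta:N(M)\oplus W(M)\to\mathbb H,\qquad(y,\xi)\mapsto(\eta_\xi,y).$$
Variation of constants gives $J=\mathrm{per}\circ\Theta$.

The map $\Theta$ sends the subspace $\{y=0,\ \xi''=0\}$ into $H^0(\mathcal E\otimes\Omega^1(S))$. By (7), this restriction depends only on $v''$. The induced map on quotients sends $(y,\xi'')$ to its Dolbeault class in $H^1(\mathcal E(-o))$, and it too depends only on $v''$.

At $w=0$ both maps are isomorphisms. Indeed, a logarithmic form is determined by its harmonic part and its residues, subject only to the residue theorem. Also $H^1(\mathcal E(-o))$ is an extension of $K''(M)$ by $M/M^H$. Together with Deligne's theorem, this proves assertion 2.

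**Dependence on $x_1,x_2,q,v'$.** By the above, $\det\Theta$, computed using (2), depends only on $v''$. Apply Lemma 1 to the connections with parameters $w$ and $(0,0,0,v'')$, which live on the same bundle $\mathcal E$. By (6),
$$\frac{\det J(w)}{\det J(0,0,0,v'')}=\frac{e^{\kappa\,\mathrm{tr}(x_1+x_2)}}{\Gamma_1^+\,\Gamma_2^+\,\widehat\Gamma_3}.$$

**Dependence on $v''$.** It remains to show that $\det J(0,0,0,v'')$ is constant. At this point $\varphi=0$, and $\nabla=d-v''$ is a holomorphic connection on the trivial bundle over the *conjugate* curve.

Its invariant direct image $\mathcal E^c$ on the conjugate projective line is independent of $v''$. So are the eigenvalues of its residues. Deligne's theorem identifies the corresponding hypercohomology with $\mathbb H$. Sequence (2) becomes
$$0\to F^c\to\mathbb H\xrightarrow{\ \mathrm{pr}\ }H^1(\mathcal E^c(-o))\to0.\tag{8}$$
Here $F^c$ is the space of invariant antiholomorphic logarithmic $M$-valued forms, and $H^1(\mathcal E^c(-o))$ is an extension of $K'(M)$ by $N(M)$.

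By Lemma 1, $\det\mathrm{per}$ is constant for the volume defined by (8). The loops are now clockwise. Reversing them only multiplies the periods by $-\rho(\gamma_i)^{-1}$, whose determinant is constant. So it suffices to show that $\det\Theta$ is constant for this volume.

The local system extends over $C$, so classes in $\mathbb H$ have residues at the $p_i$. Take the residues at $p_1$ and $p_2$ and the $Q(M)$-component of the residue at $p_3$. After a constant normalization, this gives a map
$$\mathrm{res}:\mathbb H\to M_1\oplus M_2\oplus Q(M),\qquad\mathrm{res}\,\Theta(y,\xi)=(\xi_1,\xi_2,\xi_Q).$$
On $F^c$ the map $\mathrm{res}$ is independent of $v''$ and surjective, with kernel $K''(M)$. Up to a constant, the volume of (8) is therefore the one defined by the filtration
$$\ker\mathrm{res}\cap F^c\ \subset\ \ker\mathrm{res}\cap\mathrm{pr}^{-1}N(M)\ \subset\ \ker\mathrm{res}\ \subset\ \mathbb H .$$
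Its graded pieces are $K''(M)$, $N(M)$, $K'(M)$ and $M_1\oplus M_2\oplus Q(M)$.

We claim that $\Theta$ induces the identity on each piece. This is immediate except for $K'(M)$. To treat that piece, choose an invariant function $f$, smooth off $\Sigma$, equal to $s\,r_p\log|t|^2$ near each $p\in\Sigma$. Here $r_p$ is the residue of $s^{-1}\psi$ at $p$. Then $\eta_\xi-\nabla f$ lies in the conjugate logarithmic Dolbeault complex. Its image in $K'(M)$ is the harmonic part of the smooth form $\psi-\partial f$. This harmonic part is $\xi'$, because $\psi-\xi'$ and $\partial f$ are $\partial$-exact currents.

This proves the claim, formula (5), and Theorem 2. $\square$

## 4. Proof of Theorem A

We use derived stacks and Grothendieck duality for finite morphisms [GR]. For a vector bundle $E$, write $\Pi E=\mathrm{Spec}\,\mathrm{Sym}(E^*[1])$.

### 4.1 The loop group

Let $\pi:L=\mathcal X\times_{\mathcal X\times\mathcal X}\mathcal X\to\mathcal X$ be the derived loop stack. It is a group over $\mathcal X$, whose $U$-points are pairs $(\zeta:U\to\mathcal X,\ \gamma\in\mathrm{Aut}\,\zeta)$. Its truncation is $I$. The map $\pi$ is finite, and $\pi_*\mathcal O_L$ is perfect.

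By base change, the comonad $\Delta^*\Delta_*$ is tensor product with the coalgebra $\pi_*\mathcal O_L$. Adjunction therefore gives
$$HS_k=\mathrm{Hom}^*(\pi_*\mathcal O_L,\omega^k)=H^*(L,\omega_{L/\mathcal X}\otimes\omega^k),$$
and turns Yoneda composition into convolution:
$$\alpha\cup\beta=m_*(\mathrm{pr}_1^*\alpha\cdot\mathrm{pr}_2^*\beta),\qquad m:L\times_{\mathcal X}L\to L.\tag{9}$$
We orient loops so that $m(\gamma,\gamma')=\gamma\gamma'$.

The classical HKR theorem gives an equivalence $x\mapsto e^x$ from $\Pi T$ to the identity component of $L$. On an étale affine chart, the functions on this component form the Hochschild complex, with the shuffle product and the deconcatenation coproduct. The HKR map
$$f_0\otimes\dots\otimes f_n\mapsto f_0\,df_1\cdots df_n/n!$$
is the convolution exponential of its $n=1$ component. So $e^x$ is an actual exponential in a convolution algebra. The commutator in this algebra induces the Atiyah class on $T[-1]$ ([Ra, Theorem 2]; see also [Ka, Ma]). We fix the sign of the Atiyah class in this way. These constructions commute with étale maps, so they apply to $\mathcal X$.

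For $\zeta:U\to\mathcal X$, put $\mathfrak g(U)=H^{-1}(U,\zeta^*T)$. If $U=\Pi E$ over a smooth stack through which $\zeta$ factors, this Lie algebra is nilpotent, because it is graded by positive and bounded polynomial degree. The map $\exp:\mathfrak g(U)\to\mathrm{Aut}\,\zeta$ then obeys the Campbell–Hausdorff formula.

Since $\exp$ is defined over $\mathcal X$, we have $ue^yu^{-1}=e^{u\cdot y}$ for $u\in\mathrm{Aut}\,\zeta$. Taking for $y$ the tautological element on $\Pi\zeta^*T$ shows that $e^x$ acts on $\zeta^*T$ by $e^{\mathrm{ad}\,x}$.

### 4.2 Change of variables

Let $P\to\mathcal X$ be finite, with $\mathcal O_P$ perfect over $\mathcal X$, and let $p:U\to P$ be a point. A *chart at $p$* consists of a vector bundle $E$ on $U$ and an equivalence over $U$ from $\Pi E$ to an open and closed part of $U\times_{\mathcal X}P$, taking the zero section to $p$.

The complex $\omega_{\Pi E/U}=\mathrm{Sym}(E^*[1])^\vee$ is freely generated over $\mathcal O_{\Pi E}$ by $\lambda(E)$. The generator is the Berezin integral. By base change, a chart therefore gives an isomorphism
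$$\tau:\lambda(E)\cong p^*\omega_{P/\mathcal X}.$$
This construction commutes with pullback in $U$ and with fibre products over $\mathcal X$.

**Lemma 3.** *If the transition between two charts at $p$ has linear part $J:E\to E'$, then $\tau=\tau'\circ\lambda(J)$ in $D(U)$.*

*Proof.* Restriction of $\omega_{\Pi E/U}$ to the zero section is the split projection $\mathrm{Sym}(E[-1])\to\lambda(E)$. It is dual to the inclusion of the top power in $\mathrm{Sym}(E^*[1])$. The transition acts on generators by $J^*$ plus terms of degree at least two. Products of more than $\mathrm{rk}E$ generators vanish. So it acts on the top power by the determinant of $J^*$. $\square$

We use two kinds of charts.

*Translation charts.* At a point $\gamma$ of $L$, use $y\mapsto e^y\gamma$. This gives $\omega_{L/\mathcal X}\cong\pi^*\lambda(T)$.

*Linear charts.* Let $Y$ be a component of $I$ or of the classical $I\times_{\mathcal X}I$. Its normal bundle $N_Y$ is a canonical summand of $T|_Y$. The map $y\mapsto e^y$ identifies $\Pi N_Y$ with the diagonal component of the derived product $Y\times_{\mathcal X}Y$, since it is an isomorphism on truncations and on tangent complexes. The resulting isomorphism $\omega_{Y/\mathcal X}\cong\lambda(N_Y)$ is the usual one, and it fixes the sign of the trace in §1.3.

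For a bundle $E$ on $Y$ and a point $w$ of $\Pi E$, use the chart $(y,\xi)\mapsto(w+\xi,e^y)$. Here a point of $U\times_{\mathcal X}\Pi E$ is written as a point of $\Pi E$ together with an isomorphism from its image in $\mathcal X$ to the given point of $\mathcal X$. The Berezin integral is translation invariant. So this chart gives the product of the isomorphisms $\omega_{Y/\mathcal X}\cong\lambda(N_Y)$ and $\omega_{\Pi E/Y}\cong\lambda(E)$. In particular,
$$H^*(\Pi E,\omega_{\Pi E/\mathcal X})=H^*(\Pi E,\lambda(N_Y\oplus E))=H^*(Y,\mathrm{Sym}(E[-1])\otimes\lambda(N_Y)).\tag{10}$$

Consider $\ell:\Pi T_I\to L$, $(g,x)\mapsto ge^x$. It is the identity on truncations. In the charts above it is $(y,\xi)\mapsto e^yge^{x+\xi}e^{-y}$, whose linear part is the invertible operator $D$ of §3.1. So $\ell$ is an equivalence, as in [ACH, FPSS]. With (10), it defines $\mathrm{HKR}=\ell_*$. Multiplication by functions on $\Pi T_I$ is contraction.

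### 4.3 The computation

Fix $Z$. Let $U=\Pi W(V)$, with its map $\zeta:U\to Z\to\mathcal X$. The group $H$ acts on $\mathfrak g=\mathfrak g(U)$, and there is a tautological element $w=(x_1,x_2,q,v)\in W(\mathfrak g)$. The elements $x_1,x_2,x_3$ define maps $f_i:U\to\Pi T_I$ over $e_i$, with $\ell f_i=(\zeta,g_ie^{x_i})$.

Evaluate the series of Theorem 2 at $w$. We obtain $a_i,u_i\in\mathrm{Aut}\,\zeta$ and a morphism over $\mathcal X$,
$$\Phi=(\zeta,a_1,a_2):U\to L\times_{\mathcal X}L .$$
In the linear chart of $U$ and the translation chart of the target, its linear part is $J(w)$ for the adjoint action on $V$. To see this, let $U'=\Pi(N_Z\oplus W(V))$ over $U$. Modulo fibre degree at least two, $\mathfrak g(U')$ is $\mathfrak g\ltimes M$ with $M=\mathrm{Hom}_U(N_Z\oplus W(V),V)$. Now apply the definition of $J$ to the tautological $(y,\xi)$.

The map $J(w)$ is invertible, and on truncations $\Phi$ is the inclusion of $Z$. So $\Phi$ is an equivalence onto the component of $L\times_{\mathcal X}L$ over $Z$. We compute the contribution of this component to (9).

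**Pullback.** Regard $\alpha\in HT_k$ and $\beta\in HT_l$ as classes on $\Pi T_I$ by (10). In the translation chart, $\mathrm{HKR}(\alpha)$ has coefficients in $\pi^*\lambda(T)^{1-k}$. By Lemma 3, its pullback along $\ell f_1$ is $\lambda(D_1)f_1^*\alpha$.

By Theorem 2(1), $u_1$ is an isomorphism from the point $\ell f_1$ to the point $(\zeta,a_1)$. It acts on the coefficient line by $(\det u_1)^{1-k}$. The same argument applies to $\beta$. Applying Lemma 3 again, the pullback by $\Phi$ of the integrand in (9) is
$$\nu=(\det u_1)^{1-k}(\det u_2)^{1-l}\ \lambda\big(J^{-1}\circ(D_1\oplus D_2)\big)\,(f_1^*\alpha\cdot f_2^*\beta).$$

**Pushforward.** In terms of the absolute dualizing complex, $\nu$ has coefficients in $\omega_U\otimes\zeta^*\omega^{k+l-1}$. The isomorphism $u_3:\ell f_3\cong m\Phi$ intertwines the two trace maps. It acts trivially on $\omega_U$, and by $(\det u_3)^{1-k-l}$ on the second factor. Hence
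$$(m\Phi)_*\nu=\ell_*f_{3*}\big((\det u_3)^{k+l-1}\nu\big).$$

**The constant term.** Linearize Theorem 2(1) at $w=0$. It follows that
$$(D_1(0)\oplus D_2(0))^{-1}J(0):\ N_Z\oplus V_1\oplus V_2\oplus Q\oplus K\longrightarrow N_1\oplus V_1\oplus N_2\oplus V_2$$
commutes with the projections to $V_1\oplus V_2$. On their kernels it is a map $N_Z\oplus Q\oplus K\to N_1\oplus N_2$. This map is $\iota$ on $N_Z$. On $Q$ it splits the last arrow of (1), by the case $i=3$ of Theorem 2(1). On $K$ it lifts the identification with the middle cohomology of (1), by Theorem 2(2). So its determinant is $\epsilon^{-1}$.

**The remaining factor.** The adjoint action gives a homomorphism $\mathcal A\to\mathrm{End}_{D(U)}(V)$ that sends the ideal of positive degree to a nilpotent ideal. For unipotent automorphisms of a vector bundle we have $\det=\exp\mathrm{tr}\log$, and the trace kills commutators. So the universal identities of Theorem 2 hold in $H^0(U,\mathcal O)$. There $\widehat\Gamma_i=f_i^*\widehat\Gamma$ and $\mathrm{tr}\,x_2=f_2^*c$. The total scalar factor is
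$$(\det u_1)^{1-k}(\det u_2)^{1-l}(\det u_3)^{k+l-1}\,\frac{\mathrm{Det}\,D_1\,\mathrm{Det}\,D_2}{\mathrm{Det}\,J}=e^{-kf_2^*c/2}\,\frac{f_3^*\widehat\Gamma}{f_1^*\widehat\Gamma\cdot f_2^*\widehat\Gamma}.$$

Now replace $\alpha,\beta$ by $\widehat\Gamma\alpha,\widehat\Gamma\beta$ and use the projection formula. The contribution of $Z$ to $\Psi(\alpha)\cup\Psi(\beta)$ is
$$\Psi\Big(f_{3*}\,\epsilon\big(f_1^*\alpha\cdot f_2^*(e^{-kc/2}\beta)\big)\Big).$$

The class being pushed forward is independent of $q$ and $v$. Under (10), it therefore lies in
$$\mathrm{Sym}(V_1[-1])\otimes\mathrm{Sym}(V_2[-1])\otimes\lambda(Q)\otimes\lambda(K)\otimes\lambda(N_Z)\otimes\omega^{k+l}.$$
Factor $f_3$ as $U\to\Pi V_3\to\Pi T_I$. By (3), the first map is the sum of the four maps $\bar x_1$, $\bar x_2$, $q$ and $B(v)$. Pushforward along addition is multiplication in $\mathrm{Sym}(V_3[-1])$. Pushforward along $B$, restricted to $\lambda(K)$, is $\mathrm{Pf}$. The second map is a base change of $e_3$, and gives $e_{3*}$.

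These are the steps in the definition of $\star$. Summing over $Z$ proves Theorem A. $\square$

## 5. Proofs of Theorems B and C

Put $d=\mathrm{rk}\,Q$ and $n_i=\mathrm{rk}\,N_i$.

### 5.1 The bigrading

Take $w=0$ in §3.3, with $M$ a fibre of $V$. Then $H^0(\mathcal E)=M^H$ and $H^1(\mathcal E)=K''(M)$. By (6) and the residue theorem,
$$-\deg\mathcal E=\mathrm{age}\,g_1^{-1}+\mathrm{age}\,g_2^{-1}+\mathrm{age}\,g_3 .$$
Riemann–Roch, applied to $M$ and to $M^*$, gives
$$\mathrm{rk}K''+d=\mathrm{age}\,g_1^{-1}+\mathrm{age}\,g_2^{-1}-\mathrm{age}\,g_3^{-1},\qquad\mathrm{rk}K'+d=\mathrm{age}\,g_1+\mathrm{age}\,g_2-\mathrm{age}\,g_3 .$$

Both $K'$ and $K''$ are isotropic for $B$. So $\mathrm{Pf}=0$ unless they have the same rank $r$. In that case the contribution of $Z$ to $\star$ raises both $p$ and $q$ by $r+d$. The two displayed formulas now give Theorem B. $\square$

### 5.2 Symplectic orbifolds

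Let $\sigma$ be a symplectic form on $\mathcal X$. We do not yet assume that $\mathcal X$ is proper.

The bundles $V_i$, $N_i$, $N_Z$ and $Q$ are symplectic. For a symplectic bundle $E$, let $1_E\in\det E$ be its symplectic volume element. The symmetric form $\frac1{|H|}\int_C\sigma(\cdot\wedge\cdot)$ on $K$ puts $K'$ and $K''$ in duality. Let $1_K=\bigwedge_j(e_j'\wedge e_j'')$ for dual bases. Note that $d$ and the $n_i$ are even, and that
$$r+d=(n_1+n_2-n_3)/2.\tag{11}$$

Using $\sigma$ and $1_N$, identify $HT_0$ with $\bigoplus H^p(I,\Omega^q_I)$, placed in degree $p+q+\mathrm{rk}N$. Since $\mathrm{rk}N=2\,\mathrm{age}$, this is the Chen–Ruan grading. The Chen–Ruan product [CR, FG] on Hodge cohomology is
$$\sum_Ze_{3*}\big(e_1^*\alpha\cdot e_2^*\beta\cdot c_r(K'')\big).\tag{12}$$
The opposite orientation convention for the cover replaces $K''$ by $K'$. This introduces signs $(-1)^r$, which we show below to be immaterial.

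We compare $\star$ with (12) term by term.

- Averaging $V_i\to T_Z$ is the $\sigma$-orthogonal projection. It becomes restriction of forms.
- Multiplication by $1_Q$ followed by the trace becomes the Gysin map of Hodge cohomology.
- The form $\sigma$ is invariant under the Atiyah bracket, so $\sigma([a,a'],y)=\pm\sigma([y,a],a')$. For $y\in T_Z$, the operator $[y,-]$ is the Atiyah class of $V$. So the $K'\times K''$ block of the polarization of $B$ is, up to sign, the Atiyah class of $K''$. Thus $\mathrm{Pf}(1_K)$ is its determinant, which represents $c_r(K'')$.

The last two identifications are multiplicative in direct sums, since all ranks involved are even. Conventions for traces and Chern classes therefore affect them only by factors $A_1^{d}$ and $A_2^r$, with absolute constants $A_1,A_2\in\mathbb C^\times$. So the $Z$-term of $\star$ is $A_1^dA_2^r\,t$ times the $Z$-term of (12), where $t$ is defined by
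$$\epsilon(1_{N_1}1_{N_2})=t\,1_K1_Q1_{N_Z}.$$

Let $\delta_i=\det(1-g_i|N_i)$, a positive real number. The next lemma extends a normalization found by Etingof, Negron and Schedler [NS] for transverse intersections.

**Lemma 4.** $t=(-i)^r(\delta_1\delta_2/\delta_3)^{1/2}$.

*Proof.* Work in one fibre. We may assume $V^H=0$, so that $N_Z=V$ and $Q=V_3$.

*The phase.* The group $H$ lies in a maximal compact subgroup of $\mathrm{Sp}(V)$. So there is an invariant quaternionic structure $\mathbf j$ on $V$ for which $\sigma(x,\mathbf jy)$ is a positive Hermitian form.

The complex determinant of a quaternionic space has a canonical positive ray, spanned by $\bigwedge(e_a\wedge\mathbf je_a)$ for any quaternionic basis. These rays are compatible with exact sequences. The complex (1) is quaternionic, and $1_{N_1}$, $1_{N_2}$, $1_Q$, $1_V$ are positive.

On $K$, the map $\mathbf j$ exchanges $K'$ and $K''$, and $i\int_C\sigma(e\wedge\mathbf je)>0$ for nonzero $e\in K'$. Hence $1_K$ is $i^r$ times a positive element. So $i^rt>0$.

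*The modulus.* The map $b:N_1\oplus N_2\to V$ is onto, and $b\iota=1-g_3$. Let $\mathcal K=\ker b$ and $E=\mathrm{coker}\,\iota$. Give them the volume elements $1_{\mathcal K}$ and $1_E$ induced by $1_{N_1}1_{N_2}$ and $1_V$. Then $K=\mathcal K/\iota(V_3)$.

Choose a lift $\tilde k$ of $t1_K$ to an exterior power of $\mathcal K$, and a lift $\tilde q$ of $1_Q$ along (1). By the definition of $t$,
$$1_{N_1}1_{N_2}=\iota(1_{V_3})\wedge\tilde k\wedge\iota(1_{N_3})\wedge\tilde q .$$
Since $b(\iota(1_{N_3})\wedge\tilde q)=\delta_3\,1_V$, we get
$$1_E=\tilde k\wedge\tilde q,\qquad1_{\mathcal K}=\delta_3\,\iota(1_{V_3})\wedge\tilde k.\tag{13}$$

Consider the bilinear form
$$\langle y,y'\rangle=\sigma(y_1,(1-g_1^{-1})y_1')-\sigma(y_2,(1-g_2)y_2')$$
on $N_1\oplus N_2$. Its determinant is $\delta_1\delta_2$. It satisfies
$$\langle\iota x,y'\rangle=-\sigma(g_1x,by')\quad(x\in V),\qquad\langle y,\iota x\rangle=\sigma(by,x)\quad(x\in V_3).$$
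By the first identity, it induces a pairing of $E$ with $\mathcal K$, and $\langle1_E,1_{\mathcal K}\rangle=\pm\delta_1\delta_2$. By the second, this pairing is block triangular for (13). One block is the unimodular pairing of $Q$ with $V_3$. The other is the form $\sigma(y_1-y_2,(1-g_2)y_2')$ on $K$.

The latter is, up to sign, the intersection form $\frac1{|H|}\int_C\sigma$. This is Meyer's formula [Me]. Indeed, the class $y$ is Poincaré dual to the line $\mathrm{Re}\,z=1/2$ with coefficient $\pm(y_1-y_2)$. The class $y'\in\mathcal K$ has a compactly supported representative whose integral over that line is $\pm(1-g_2)y_2'$.

The intersection form has determinant $\pm1$ on $1_K$. Therefore $\delta_1\delta_2=\pm\delta_3t^2$. $\square$

**Proof of Theorem C.** Rescale each sector by $\det(1-g|N)^{1/2}A_1^{\mathrm{rk}N/2}$. By Lemma 4 and (11), the product $\star$ becomes (12) with the $Z$-term multiplied by $A^r$, for an absolute constant $A$.

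We determine $A^2$ from one example. Let $Y$ be the total space of $\mathcal O(1)$ on $\mathbb P^2$. Let $\mathbb Z/3=\langle g\rangle$ scale its fibres, and take $\mathcal X=[T^*Y/(\mathbb Z/3)]$. The fixed locus is $T^*\mathbb P^2$, with normal bundle $\mathcal O(1)\oplus\mathcal O(-1)$. Let $h=c_1(\mathcal O(1))$ in its Hodge cohomology. Restriction to the zero section shows that $h^2\ne0$.

For the pairs $(g,g)$ and $(g^2,g^2)$ the curve $C$ is elliptic, and the bundles $K''$ are $\mathcal O(1)$ and $\mathcal O(-1)$ in some order. For $(g,g^2)$ and $(g,1)$ we have $K=0$. Let $\mathbf 1_g$ be the unit class of the sector of $g$. The self-intersection formula gives
$$(\mathbf 1_g\mathbf 1_g)\mathbf 1_{g^2}=-A^2h^2\,\mathbf 1_g,\qquad\mathbf 1_g(\mathbf 1_g\mathbf 1_{g^2})=-h^2\,\mathbf 1_g .$$
The product is associative by Theorem A. So $A^2=1$.

Since $d$ is even, (11) shows that a factor $(-1)^r$ is removed by rescaling each sector by $(-1)^{\mathrm{rk}N/2}$. Thus, for every symplectic $\mathcal X$, the ring $HH^*(\mathcal X)$ is isomorphic to the Hodge cohomology of $I$ with the product (12).

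If $\mathcal X$ is proper, the Hodge decomposition identifies this ring with $H^*_{CR}(\mathcal X,\mathbb C)$. Comparing algebraic and topological Chern classes and Gysin maps contributes a factor $(2\pi i)^{\pm(r+d)}$, which is again removed by (11). $\square$
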